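\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}

\title{Critical points and gradient flows of the energy\\ of maps into CAT(1)-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend the regularity theorems of H\'elein and Bethuel to arbitrary complete $\CAT(1)$-spaces. Weakly harmonic maps from surfaces are locally Lipschitz, and stationary harmonic maps from $n$-manifolds are locally Lipschitz outside a closed set of $(n-2)$-dimensional Hausdorff measure zero. The maps need not be minimizing, their images need not be small, and the target need not be locally compact. Both results come from an $\ve$-regularity theorem whose constants depend only on $n$. Its proof uses no embedding, moving frame or Hardy space. Instead, we patch together the gradients of distance functions along a dyadic stopping time. Applications to the harmonic map flow from surfaces include an evolution variational inequality, a contraction estimate, and the uniqueness of weak solutions with non-increasing energy.
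\end{abstract}

\section{Introduction}

Gradient flows on spaces with upper curvature bounds have been closely tied to harmonic maps from the beginning. Jost \cite{Jo} and Mayer \cite{Ma} constructed the flows of convex functions on $\CAT(0)$-spaces, and applied them to the energy
\[ E(u)=\frac12\int_M|\nabla u|^2\,d\mu \]
of maps from a Riemannian manifold $M$ into a $\CAT(0)$-space. In that setting $E$ is convex. Its critical points are minimizers and are locally Lipschitz (\cite{GS}, \cite{KS}), and its flow was recently shown to be locally Lipschitz as well (\cite{LSSW}, \cite{ZZ}).

Ohta and P\'alfia \cite{OP} carried the abstract theory over to semi-convex functions on $\CAT(1)$-spaces (see \cite{GN}, \cite{La} for later developments). The energy of maps into a $\CAT(1)$-space, however, is not semi-convex. If $u$ maps a closed manifold into the equator of $\Sph^2$, then pushing it along the meridians gives an $L^2$-geodesic with energy $E(u)\cos^2s$, and $E(u)$ can be arbitrarily large. Critical points need no longer be minimizers, and two basic questions arise. Are critical points regular? Is the gradient flow determined by the initial map?

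For smooth compact targets the answers are known. Weakly harmonic maps from surfaces are smooth by H\'elein \cite{He}. Stationary harmonic maps are smooth outside a closed $\mathcal H^{n-2}$-null set by Evans \cite{Ev} (for spheres) and Bethuel \cite{Be}; see also \cite{RS}. The flow from a surface is unique among weak solutions with non-increasing energy by Freire \cite{Fr}. The proofs for general targets embed the target in a Euclidean space, choose a good frame along the map, and use compensated compactness. A $\CAT(1)$-space has no such embedding, its tangent cones are not linear, and its curvature is not bounded below. As far as we know, the published regularity theory for these targets treats only maps that are locally minimizing, possibly away from isolated points (\cite{Se}, \cite{Fu}, \cite{BF1}, \cite{BF2}, \cite{ZZZ}, \cite{Ge}).

We obtain all three theorems for every complete $\CAT(1)$-space $X$. Here a map $u\in W^{1,2}(M,X)$ is called weakly harmonic if its energy does not decrease to first order when it is deformed along geodesics of $X$ (Definition~\ref{df:weak}).
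\begin{itemize}
\item If $\dim M=2$, then every weakly harmonic map is locally minimizing and locally Lipschitz (Theorem~\ref{th:surf}).
\item If $\dim M=n\ge3$, then every stationary harmonic map has these properties outside a closed set $\Sigma$ with $\mathcal H^{n-2}(\Sigma)=0$ (Theorem~\ref{th:stat}).
\item On a closed surface, a weak solution of the harmonic map flow with non-increasing energy is determined by its initial map (Theorem~\ref{th:flow}).
\end{itemize}
The common source is an $\ve$-regularity theorem (Theorem~\ref{th:eps}). Its constants depend only on $n$, so that for smooth targets they involve neither the dimension of the target nor a lower curvature bound.

Two elementary facts replace the moving frame. Let $u$ be weakly harmonic, $p\in X$ and $f:=d(u,p)$.
\begin{enumerate}[(A)]
\item \emph{Comparison}: we have $\Div(\sin f\,\nabla f)\ge\cos f\,|\nabla u|^2$ where $f<3/2$ (Lemma~\ref{lm:comp}).
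\item \emph{Change of base point}: let $V$ be a vector field with $|V|\le|\nabla u|$ and $\Div V\ge0$, and put $w:=\sin f/\sin\sigma$ with $0<\sigma\le1/2$. Then $(1-w)V+w\nabla f$ has the same two properties where $f<\sigma$.
\end{enumerate}
The field $\nabla f$ has non-negative divergence as long as $u$ stays near $p$. By (B) we can pass to a new base point before $u$ leaves this range, with no loss in the divergence. We do so on dyadic cubes, each time the averages of $u$ have travelled a fixed distance. Only the cut-off functions of the cubes produce an error. Averaging over the stopping levels shows that the total error is at most
\[ C\,\omega\int|\nabla u|^2,\qquad \omega:=\sup_{B(x,r)}r^{1-n}\int_{B(x,r)}|\nabla u| \]
(Lemma~\ref{lm:key}). When the energy is small, this is small compared with the oscillation $\omega$ itself. Hence $f$ is subharmonic to the precision needed for a decay estimate.

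Several steps have predecessors. Inequality (A) is the familiar consequence of the Hessian comparison. The computation behind (B) is related to the monotonicity formula for one-dimensional varifolds \cite{AA}, and monotonicity in the target was used by Gr\"uter \cite{Gr} for weakly conformal surfaces. Iterating a Morrey norm of exponent below $2$, with the energy as a small factor, follows \cite{RS}. The summation over scales uses Hedberg's argument \cite{Hed}, and the selection of a good scale by a Green function is in the manner of \cite{GH}. The patching construction of Section~\ref{sc:key} appears to be new.

Section~\ref{sc:prel} contains background material and two first variation inequalities. The key lemma is proved in Section~\ref{sc:key}. We deduce the regularity theorems in Section~\ref{sc:reg} and study the flow in Section~\ref{sc:flow}.

\section{Preliminaries}\label{sc:prel}

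Throughout, $(X,d)$ is a complete geodesic $\CAT(1)$-space, and $(M,g)$ is a smooth Riemannian manifold without boundary, of dimension $n\ge2$ and with volume measure $\mu$.

\subsection{$\CAT(1)$-spaces}

Our reference is \cite{BH}. After scaling, every compact geodesic space with curvature locally bounded above is a $\CAT(1)$-space. This includes all closed Riemannian manifolds.

If $d(y,z)<\pi$, we denote by $y\#_tz$, $t\in[0,1]$, the unique minimal geodesic from $y$ to $z$. We set $y\#_0z:=y$ for all $y,z$. Let $y,y'$ have distances $a,a'\in(0,\pi/2)$ from $p$, and let $z,z'$ be the points at distances $b,b'$ from $p$ on the geodesics from $p$ to $y,y'$. Triangle comparison and the spherical law of cosines give
\begin{equation}\label{eq:hav}
\sin^2\frac{d(z,z')}2\le\sin^2\frac{b-b'}2+\frac{\sin b\sin b'}{\sin a\sin a'}\Big\{\sin^2\frac{d(y,y')}2-\sin^2\frac{a-a'}2\Big\}.
\end{equation}
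It follows that $(t,y,z)\mapsto y\#_tz$ is Lipschitz on the set where $d(y,z)\le3/2$ or $t=0$.

Let $(Y,\rho)$ be the Euclidean cone over $X$. We write its points as $ry$ with $r\ge0$ and $y\in X$, and identify $X$ with $\{r=1\}$. Thus, for $y,y'\in X$,
\begin{equation}\label{eq:cone}
\rho(y,y')=2\sin\frac{\min\{d(y,y'),\pi\}}2,\qquad \rho^2(ry,r'y')=(r-r')^2+rr'\rho^2(y,y').
\end{equation}
By Berestovskii's theorem (\cite[Theorem~II.3.14]{BH}), $Y$ is a $\CAT(0)$-space. Its geodesics, denoted by $[y,z]_t$, therefore satisfy (\cite[Corollary~2.5]{Stu})
\begin{equation}\label{eq:quad}
\rho^2([y,z]_t,[y',z']_t)\le(1-t)\rho^2(y,y')+t\rho^2(z,z')-t(1-t)\{\rho(y,z)-\rho(y',z')\}^2.
\end{equation}

\subsection{Sobolev maps}

We use the Korevaar--Schoen space $W^{1,2}(M,X)$, whose elements have essentially separable range. The energy density $|\nabla u|^2$ is normalized to be the usual one for smooth maps. We need the following standard facts (\cite{KS}, \cite[\S4]{LW}, \cite{GTy}).
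\begin{enumerate}[(S1)]
\item At almost every $x$ there is a non-negative quadratic form $g_u$ on $T_xM$ such that
\[ d\big(u(\exp_x\xi),u(x)\big)=g_u(\xi,\xi)^{1/2}+o(|\xi|) \]
in the sense of approximate limits, and $|\nabla u|^2=\operatorname{tr}g_u$. (For the form being quadratic, apply \cite[Theorem~2.3.2]{KS} in $Y$.)
\item A Lipschitz function of finitely many Sobolev maps is a Sobolev map. The energy on any open set is lower semi-continuous under $L^2$-convergence.
\item If $A$ is a ball or a cube in $\R^n$ on which $g$ is within a factor $2$ of the Euclidean metric, then
\[ \fint_A\fint_Ad\big(u(x),u(y)\big)\,dx\,dy\le C(n)\diam A\fint_A|\nabla u|\,dx. \]
\end{enumerate}
By (S1), inequalities between distances yield inequalities between energy densities. In particular $|\nabla d(u,p)|\le|\nabla u|$. Moreover, $|\nabla u|$ is the same for $d$ and for $\rho$, and two maps have the same density almost everywhere on the set where they agree.

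By a \emph{test function} we mean a non-negative function in $W^{1,2}\cap L^\infty$ with compact support. For an $L^2$-vector field $V$ and $\theta\in L^1_{\rm loc}$, we write $\Div V\ge\theta$ if
\[ \int\{\langle\nabla\eta,V\rangle+\eta\theta\}\,d\mu\le0 \]
for all test functions $\eta$. For non-negative $w\in W^{1,2}\cap L^\infty$, testing with $w\eta$ gives the product rule
\begin{equation}\label{eq:prod}
\Div V\ge\theta\quad\Longrightarrow\quad\Div(wV)\ge w\theta+\langle\nabla w,V\rangle.
\end{equation}

\subsection{Weakly harmonic maps}

Let $u\in W^{1,2}(M,X)$. A map $v\in W^{1,2}(M,X)$ is \emph{admissible} for $u$ if $d(u,v)\le1$ almost everywhere and $v=u$ outside a compact set. We then put
\[ dE_u(v):=\liminf_{s\downarrow0}\frac{E(u\#_sv)-E(u)}s. \]

\begin{definition}[Weakly harmonic maps]\label{df:weak}
Let $0\le h\in L^1_{\rm loc}(M)$. We say that $u$ has \emph{tension at most $h$} if
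\[ dE_u(v)\ge-\int_Mh\,d(u,v)\,d\mu \]
for all admissible $v$. If this holds with $h=0$, then $u$ is \emph{weakly harmonic}. A weakly harmonic map is \emph{stationary} if, in addition, $\frac d{ds}|_{s=0}E(u\circ\Phi_s)=0$ for the flow $\Phi_s$ of every compactly supported smooth vector field.
\end{definition}

If $X$ is a closed Riemannian manifold, then $v=\exp_u\xi$ and $dE_u(v)=\int\langle\nabla u,\nabla\xi\rangle\,d\mu$, so these are the usual notions. A map at which the local slope of $E$ on $L^2(M,X)$ vanishes (compare \cite[Theorem~4.10]{OP}) is weakly harmonic. Since our regularity theorems are local, it is enough for them that Definition~\ref{df:weak} holds near each point.

\begin{lemma}[Comparison]\label{lm:comp}
Let $u$ have tension at most $h$, and put $f:=d(u,p)$ for some $p\in X$. Then, for every test function $\eta$ vanishing almost everywhere on $\{f\ge3/2\}$,
\begin{equation}\label{eq:comp}
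\int\big\{\sin f\,\langle\nabla\eta,\nabla f\rangle+\eta\cos f\,|\nabla u|^2\big\}\,d\mu\le\int\eta h\sin f\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\eta\le1$. The map $v:=u\#_{\eta\sin f/f}\,p$ is admissible, and $d(u,v)=\eta\sin f$. The distance from $u_s:=u\#_sv$ to $p$ is $f_s:=f-s\eta\sin f$. By \eqref{eq:hav} and (S1),
\[ |\nabla u_s|^2\le|\nabla f_s|^2+\frac{\sin^2f_s}{\sin^2f}\big(|\nabla u|^2-|\nabla f|^2\big) \]
almost everywhere on $\{0<f<3/2\}$. The right-hand side equals
\[ |\nabla u|^2-2s\big\{\sin f\,\langle\nabla\eta,\nabla f\rangle+\eta\cos f\,|\nabla u|^2\big\}+O(s^2)\big(|\nabla u|^2+|\nabla\eta|^2\big). \]
Outside this set we have $u_s=u$, and the expression in braces vanishes almost everywhere. Integrating and using Definition~\ref{df:weak}, we obtain \eqref{eq:comp}.
\end{proof}

The next lemma measures the failure of the convexity of $E$ by the quadratic form
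\[ \mathcal Q_u(\zeta):=\int_M\big\{|\nabla\zeta|^2-|\nabla u|^2\zeta^2\big\}\,d\mu. \]
It will not be used before \S\ref{ssc:min}. Related estimates for maps into small balls are found in \cite{Se}, \cite{BF2}.

\begin{lemma}[Defect of convexity]\label{lm:conv}
Let $u,v\in W^{1,2}(M,X)$ agree outside a compact set, and put $\theta:=\min\{d(u,v),\pi\}$ and $\hat v:=u\#_{\sin\theta/\theta}\,v$. Then $\hat v$ is admissible for $u$, and
\[ dE_u(\hat v)\le E(v)-E(u)-\frac12\mathcal Q_u\big(\rho(u,v)\big). \]
\end{lemma}

\begin{proof}
For $y,z\in X$ and $\theta=\min\{d(y,z),\pi\}$, put $\Gamma_s(y,z):=y\#_{s\sin\theta/\theta}\,z$. If $0<\theta<\pi$, the cone over the geodesic from $y$ to $z$ is a flat sector. Hence $[y,z]_t=r\Gamma_s(y,z)$, where
\[ t=t(s,\theta)=\frac{\sin(s\sin\theta)}{\sin(s\sin\theta)+\sin(\theta-s\sin\theta)},\qquad r^2=1-t(1-t)\rho^2(y,z). \]
Dividing the numerator and the denominator by $\sin\theta$, we see that $t$ extends smoothly to $[0,1]\times[0,\pi]$, with $t(s,0)=s$ and $t(s,\pi)=s/(1+2s)$. The identity $[y,z]_t=r\Gamma_s(y,z)$ remains true for $\theta\in\{0,\pi\}$, and $r$ is bounded away from $0$. Since $t(0,\cdot)=0$ and $\partial_st(0,\cdot)=1$, we have $|t-s|+|\partial_\theta t|\le Cs^2$.

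For a second pair $(y',z')$, it follows from \eqref{eq:cone} and \eqref{eq:quad} that
\begin{align*}
&\sqrt{rr'}\,\rho\big(\Gamma_s(y,z),\Gamma_s(y',z')\big)\\
&\le\Big((1-t)\rho^2(y,y')+t\rho^2(z,z')-t(1-t)\{\rho(y,z)-\rho(y',z')\}^2\Big)^{1/2}+2|t-t'|.
\end{align*}
Thus $\Gamma_s$ is locally Lipschitz for $d$ with a uniform constant, and hence Lipschitz because $X$ is geodesic. So $\hat v=\Gamma_1(u,v)$ is admissible. By (S1), the map $u\#_s\hat v=\Gamma_s(u,v)$ has energy density at most
\[ |\nabla u|^2+s\big\{|\nabla v|^2-|\nabla u|^2-|\nabla\rho(u,v)|^2+\rho^2(u,v)|\nabla u|^2\big\}+Cs^2\big(|\nabla u|^2+|\nabla v|^2\big). \]
Integration completes the proof.
\end{proof}

\section{Key lemma}\label{sc:key}

In this section and in \S\ref{ssc:eps}, $B(x,r)$ is a Euclidean ball, $B_r:=B(0,r)$, and $C$ denotes constants depending only on $n$. Gradients, norms and divergences refer to a Riemannian metric $g$ within a factor $2$ of the Euclidean one. Averages refer to the Lebesgue measure $dx$. For a ball $B$, we set
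\[ \omega(B):=\sup_{B(x,r)\subset B}r^{1-n}\int_{B(x,r)}|\nabla u|\,dx. \]
By (S3), for each ball or cube $A$ we can fix a point $p_A\in X$ such that
\begin{equation}\label{eq:mean}
\fint_Ad(u,p_A)\,dx\le C\diam A\fint_A|\nabla u|\,dx.
\end{equation}
For $\sigma\in(0,1/2]$, define
\[ \beta_\sigma(a):=\frac{\sin\min\{a,\sigma\}}{\sin\sigma},\qquad\beta_\sigma'(a):=\frac{\cos a}{\sin\sigma}\,\one_{\{a<\sigma\}}\qquad(a\ge0). \]
Finally, put $L:=5\sqrt n$.

\begin{lemma}[Key lemma]\label{lm:key}
There is $\omega_0=\omega_0(n)>0$ with the following property. Let $u\in W^{1,2}(B_L,X)$ have tension at most $h$, and assume
\[ \omega:=\omega(B_L)\le\omega_0,\qquad\cE:=\int_{B_L}|\nabla u|^2\,dx\le1. \]
Put $f:=d(u,p_{B_1})$. Then there is a measurable set $S\subset B_1$ such that
\begin{equation}\label{eq:S}
f<\frac12\ \text{ on }B_1\setminus S,\qquad\int_S|\nabla u|\,dx\le C\omega\sqrt\cE,
\end{equation}
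and, for all $\sigma\in(0,1/2]$ and all Lipschitz functions $\phi\ge0$ vanishing outside $B_1$,
\begin{equation}\label{eq:key}
\int_{B_1\setminus S}\phi\,\beta'_\sigma(f)|\nabla u|^2\,d\mu+\int\beta_\sigma(f)\langle\nabla\phi,\nabla f\rangle\,d\mu\le C\Lip(\phi)\Big(\omega\sqrt\cE+\int_{B_1}h\,dx\Big).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\omega>0$.

\smallskip\noindent\emph{Step 1: Dyadic averages.}
For $k\ge0$, put $r_k:=2^{-k}$, and let $\cD_k$ be the family of half-open dyadic cubes of side $r_k$ that meet $B_1$. We write $2Q$ for the concentric double of $Q$. For $Q\in\cD_k$ with $k\ge1$, let $\widehat Q\in\cD_{k-1}$ be its parent, and put $\delta_Q:=d(p_Q,p_{\widehat Q})$. For $x\in B_1$, let $Q_k(x)\in\cD_k$ be the cube containing $x$, and set
\[ a_k(x):=r_k^{1-n}\int_{B(x,4\sqrt n\,r_k)}|\nabla u|\,dy,\qquad I_k(x):=\sum_{j\ge k}a_j(x). \]
At every Lebesgue point $x$ of $u$ we have $p_{Q_k(x)}\to u(x)$.

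If $Q\in\cD_k$ and $x\in2Q\cap B_1$, then $B(x,4\sqrt n\,r_k)$ contains $Q$, $\widehat Q$ and $Q_k(x)$. Hence (S3) and \eqref{eq:mean} give, for almost every such $x$,
\begin{equation}\label{eq:chain}
\delta_Q\le Ca_k(x),\qquad d(p_Q,p_{Q_k(x)})\le Ca_k(x),\qquad d\big(u(x),p_Q\big)\le CI_k(x).
\end{equation}
In the same way, $d(p_{B_1},p_{Q_0(x)})\le Ca_0(x)$ and $f(x)\le CI_0(x)$.

We have $a_k\le C\omega$, and $\|a_k\|_{L^1(B_1)}\le Cr_k\omega$ by Fubini's theorem. Thus $\|a_k\|_{L^2(B_1)}\le C\omega r_k^{1/2}$, and
\begin{equation}\label{eq:I0}
\|I_0\|_{L^2(B_1)}\le C\omega.
\end{equation}
Let $m$ be the Hardy--Littlewood maximal function of $|\nabla u|\one_{B_L}$. At a point where $m<\infty$, put $y_k:=r_km/\omega$. Then $a_k\le C\omega\min\{y_k,1\}$, and summing geometric series gives $I_k\le C\omega\min\{y_k,y_k^{1/2}\}$. Consequently
\begin{equation}\label{eq:hed}
\sum_{k\ge0}\frac{a_kI_k}{r_k}\le C\omega m\sum_{k\ge0}\min\{y_k,y_k^{-1/2}\}\le C\omega m.
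\end{equation}

\smallskip\noindent\emph{Step 2: Selection of cubes.}
Put $\Lambda(Q):=0$ for $Q\in\cD_0$, and $\Lambda(Q):=\Lambda(\widehat Q)+\delta_Q$ for the other cubes. Given $t\in[1/8,1/4]$, we call the numbers $t+j/4$ $(j=0,1,2,\dots)$ \emph{levels}. A cube $Q\in\cD_k$, $k\ge1$, is \emph{selected} if the interval $(\Lambda(\widehat Q),\Lambda(Q)]$ contains a level. The set of $t$ for which a given $Q$ is selected has measure at most $\delta_Q$.

Let $\beta:=\beta_{1/2}$. For $Q\in\cD_k$, choose $\chi_Q$ with $\one_Q\le\chi_Q\le\one_{2Q}$, supported in the interior of $2Q$, and with $|\nabla\chi_Q|\le C/r_k$. Define
\[ e:=\sum_{Q\ \rm selected}|\nabla\chi_Q|\,\beta\big(d(u,p_Q)\big)\,|\nabla u|. \]
We have $\beta(a)\le Ca$, and a point lies in $2Q$ for at most $3^n$ cubes $Q\in\cD_k$. So \eqref{eq:chain} and \eqref{eq:hed} yield
\[ \int_{1/8}^{1/4}e\,dt\le C\sum_k\frac{a_kI_k}{r_k}|\nabla u|\le C\omega m|\nabla u| \]
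almost everywhere on $B_1$. By the maximal inequality in $L^2$, we can fix $t$ such that
\begin{equation}\label{eq:err}
\int_{B_1}e\,d\mu\le C\omega\cE.
\end{equation}

Enumerate the selected cubes as $Q^1,Q^2,\dots$ in order of non-increasing size, and put
\[ p_i:=p_{Q^i},\qquad f_i:=d(u,p_i),\qquad\chi_i:=\chi_{Q^i},\qquad w_i:=\chi_i\beta(f_i). \]
We also put $p_0:=p_{B_1}$, $f_0:=f$ and $w_0:=1$. We claim that, for almost every $x\in B_1$ and all $i\ge0$,
\begin{equation}\label{eq:cover}
w_i(x)>0\ \text{ and }\ f_i(x)>1\quad\Longrightarrow\quad w_j(x)=1\ \text{ for some }j>i.
\end{equation}
Indeed, let $Q^i\in\cD_k$, with $k:=0$ if $i=0$. If $\omega_0$ is small, then \eqref{eq:chain} gives $d(p_i,p_{Q_k(x)})\le1/8$, and $\delta_Q\le1/8$ for all cubes $Q$. Since $p_{Q_l(x)}\to u(x)$, the difference $\Lambda(Q_l(x))-\Lambda(Q_k(x))$ eventually exceeds $1/4$. Hence there is a first $l>k$ for which $Q_l(x)$ is selected, say $Q_l(x)=Q^j$, and then $j>i$. By the minimality of $l$,
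\[ \Lambda\big(Q_{l-1}(x)\big)-\Lambda\big(Q_k(x)\big)<\frac14. \]
Thus $d(p_i,p_j)\le1/8+1/4+1/8=1/2$, and so $f_j(x)>1/2$. As $\chi_j(x)=1$, this proves \eqref{eq:cover}.

If $x\in B_1$ lies in $2Q$ for a selected cube $Q$, then it lies in the doubles of all the ancestors of $Q$. Therefore $1/8\le\Lambda(Q)\le CI_0(x)$ by \eqref{eq:chain}. Take $S:=\{I_0>c\}$, enlarged by a null set, with $c=c(n)>0$ small. Then
\begin{equation}\label{eq:good}
f<\frac12\quad\text{and}\quad w_i=0\ \text{ for all }i\ge1\qquad\text{on }B_1\setminus S.
\end{equation}
By \eqref{eq:I0}, $S$ has measure at most $C\omega^2$. The Cauchy--Schwarz inequality now gives \eqref{eq:S}.

\smallskip\noindent\emph{Step 3: The field attached to one base point.}
Let $\psi(a):=\min\{1,\max\{3-2a,0\}\}$. For $q\in X$, put $f_q:=d(u,q)$ and
\[ Z_{q,\sigma}:=\psi(f_q)\beta_\sigma(f_q)\nabla f_q. \]
We claim that
\begin{equation}\label{eq:Z}
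|Z_{q,\sigma}|\le\beta_\sigma(f_q)|\nabla u|,\qquad\Div Z_{q,\sigma}\ge\big\{\beta'_\sigma(f_q)-3\cdot\one_{\{f_q>1\}}\big\}|\nabla u|^2-\beta_\sigma(f_q)h.
\end{equation}
The first inequality is clear. The function $\kappa(a):=\psi(a)\beta_\sigma(a)/\sin a$, extended by $0$ for $a\ge3/2$, is Lipschitz. Applying \eqref{eq:comp} to $\eta\kappa(f_q)$, we find
\[ \Div Z_{q,\sigma}\ge\kappa(f_q)\cos f_q\,|\nabla u|^2+\kappa'(f_q)\sin f_q\,|\nabla f_q|^2-\beta_\sigma(f_q)h. \]
Where $f_q<\sigma$, the function $\kappa$ is constant, and the first two terms add up to $\beta'_\sigma(f_q)|\nabla u|^2$. Where $\sigma\le f_q\le1$, they add up to $\cot f_q\,(|\nabla u|^2-|\nabla f_q|^2)\ge0$. Where $f_q>1$, their sum is at least $-3|\nabla u|^2$. This proves \eqref{eq:Z}.

\smallskip\noindent\emph{Step 4: Patching.}
Put $Z_i:=Z_{p_i,1/2}$ for $i\ge1$, and define
\[ V_0:=Z_{p_0,\sigma},\qquad V_i:=(1-w_i)V_{i-1}+\chi_iZ_i. \]
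Since $|\chi_iZ_i|\le w_i|\nabla u|$, induction gives
\begin{equation}\label{eq:V}
|V_i|\le|\nabla u|\qquad\text{for all }i.
\end{equation}
Suppose that $\Div V_{i-1}\ge\theta$. By \eqref{eq:prod} and \eqref{eq:Z},
\begin{align*}
\Div V_i\ge{}&(1-w_i)\theta+\chi_i\beta'(f_i)\big\{|\nabla u|^2-\langle\nabla f_i,V_{i-1}\rangle\big\}\\
&+\big\langle\nabla\chi_i,Z_i-\beta(f_i)V_{i-1}\big\rangle-3w_i\one_{\{f_i>1\}}|\nabla u|^2-w_ih.
\end{align*}
The second term on the right is non-negative by \eqref{eq:V}; this is the fact (B) of the introduction. The third term is at least $-2|\nabla\chi_i|\beta(f_i)|\nabla u|$. By induction,
\begin{equation}\label{eq:div}
\Div V_N\ge\beta'_\sigma(f)|\nabla u|^2\prod_{j=1}^N(1-w_j)-3T_N|\nabla u|^2-h-2\sum_{i=1}^N|\nabla\chi_i|\beta(f_i)|\nabla u|,
\end{equation}
where
\[ T_N:=\sum_{i=0}^Nw_i\one_{\{f_i>1\}}\prod_{j=i+1}^N(1-w_j). \]
Note that $0\le T_N\le1$, because $T_N=(1-w_N)T_{N-1}+w_N\one_{\{f_N>1\}}$.

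For almost every $x\in B_1$ we have $I_k(x)\to0$. By \eqref{eq:chain}, only finitely many $i$ then satisfy $w_i(x)>0$ and $f_i(x)>1$. By \eqref{eq:cover}, the term of $T_N(x)$ corresponding to each of them vanishes for large $N$. Dominated convergence thus gives
\begin{equation}\label{eq:T}
\lim_{N\to\infty}\int_{B_1}T_N|\nabla u|^2\,d\mu=0.
\end{equation}
(If only finitely many cubes are selected, the integral vanishes for the last $N$.)

Now test \eqref{eq:div} with $\phi$. On $B_1\setminus S$, \eqref{eq:good} shows that the product in \eqref{eq:div} equals $1$ and that $V_N=\beta_\sigma(f)\nabla f$. On $S$, both of these vector fields are bounded by $|\nabla u|$. Hence the left-hand side of \eqref{eq:key} is at most
\[ 2\int_S|\nabla\phi||\nabla u|\,d\mu+\sup\phi\int_{B_1}\big(3T_N|\nabla u|^2+h+2e\big)\,d\mu. \]
We conclude by \eqref{eq:S}, \eqref{eq:err}, \eqref{eq:T} and $\cE\le\sqrt\cE$.
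\end{proof}

\begin{remark}
(a) Cutting off a single distance function leaves an error of order $\cE$ in the divergence, and this can be much larger than $\omega$. The point of \eqref{eq:err} is the additional factor $\omega$. For smooth targets, such a factor is usually obtained from the duality of the Hardy space and BMO.

(b) The exact coefficients in \eqref{eq:comp} matter, since they allow a change of base point without loss. A bound $|\Delta u|\le C|\nabla u|^2$ gives \eqref{eq:comp} only up to a relative error of order $f$. Such a bound does not imply continuity even for $n=2$, by Frehse's example \cite{Fre}.
\end{remark}

\section{Applications to harmonic maps}\label{sc:reg}

\subsection{$\ve$-regularity}\label{ssc:eps}

\begin{theorem}[$\ve$-regularity]\label{th:eps}
There are $\ve_0,\alpha\in(0,1)$ and $C>0$, depending only on $n$, with the following property. Let $g$ be a Riemannian metric on $B_1\subset\R^n$ with $|g_{ij}-\delta_{ij}|\le\ve_0$, and let $u\in W^{1,2}(B_1,X)$ have tension at most $h$. Assume that, for some $\ve\le\ve_0$ and all $B(x,r)\subset B_1$,
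\[ r^{2-n}\int_{B(x,r)}|\nabla u|^2\,dx\le\ve^2,\qquad r^{2-n}\int_{B(x,r)}h\,dx\le\ve\sqrt r. \]
Then, after modification on a null set,
\[ d\big(u(x),u(y)\big)\le C\ve|x-y|^\alpha\qquad\text{for all }x,y\in B_{1/2}. \]
\end{theorem}

\begin{proof}
Put $A(x,r):=r^{1-n}\int_{B(x,r)}|\nabla u|\,dx$, so that $A(x,r)\le C\ve$. Fix a ball $B\subset B_1$, and set
\[ \bar\omega:=\omega(B)+\frac1{\ve_0}\sup_{B(x,r)\subset B}r^{2-n}\int_{B(x,r)}h\,dx. \]
We may assume $\bar\omega>0$. We denote by $C_l$ constants depending only on $n$ and $l$, and non-decreasing in $l$.

\smallskip\noindent\emph{Step 1: A square function estimate.}
Let $l\ge2$, and let $\ve_0$ be small depending on $n$ and $l$. We claim that, whenever $B(x,Lr)\subset B$,
\begin{equation}\label{eq:sq}
\sum_{j=2}^lA(x,2^{-j}r)^2\le C\bar\omega\big\{A(x,r)+C_l\ve_0\bar\omega\big\}.
\end{equation}
Rescale $B(x,r)$ to $B_1$, which replaces $h$ by $r^2h$. Lemma~\ref{lm:key} applies with $\omega\le C\ve_0$ and $\cE\le C\ve_0^2$, and the right-hand side of \eqref{eq:key} is at most $C\Lip(\phi)\ve_0\bar\omega$. Replacing $g$ by the Euclidean metric in the second integral of \eqref{eq:key} causes an error of the same size.

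Put $F_\sigma(a):=\int_0^a\beta_\sigma$, so that $\max\{a-\sigma,0\}\le F_\sigma(a)\le a$. With $r_j=2^{-j}$ as before, we use the radial function $\phi$ which vanishes outside $B_1$ and satisfies
\[ -\phi'(\varrho)=\frac{\min\{1,(\varrho/r_l)^n\}-\varrho^n}{n|B_1|\varrho^{n-1}},\qquad0<\varrho<1. \]
Its Euclidean Laplacian is $\one_{B_1}/|B_1|-\one_{B_{r_l}}/|B_{r_l}|$. Moreover, $\Lip(\phi)\le C_l$ and $\phi\ge C^{-1}\sum_{j=2}^lr_j^{2-n}\one_{B_{r_j}}$. Since $\beta'_\sigma\ge1/(2\sigma)$ on $[0,\sigma)$, an integration by parts in \eqref{eq:key} together with \eqref{eq:mean} gives
\begin{equation}\label{eq:green}
\frac1{C\sigma}\sum_{j=2}^lr_j^{2-n}\int_{(B_{r_j}\setminus S)\cap\{f<\sigma\}}|\nabla u|^2\,dx+\fint_{B_{r_l}}F_\sigma(f)\,dx\le\Theta,
\end{equation}
where $\Theta:=CA(0,1)+C_l\ve_0\bar\omega$. We require $C_l\ve_0\le1$, so that $\Theta\le C\bar\omega$.

Using \eqref{eq:green} with $j$ in place of $l$ and letting $\sigma\downarrow0$, we get $\fint_{B_{r_j}}f\,dx\le C\bar\omega$ for $2\le j\le l$. The mean oscillation of $f$ on every ball in $B_L$ is at most $C\bar\omega$ by (S3). Hence the John--Nirenberg inequality yields
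\begin{equation}\label{eq:JN}
\fint_{B_{r_j}}(1+f/\bar\omega)^2\,dx\le C,\qquad2\le j\le l.
\end{equation}
Put $\sigma_i:=\min\{2^i\bar\omega,1/2\}$. As $f<1/2$ on $B_1\setminus S$, we have there
\[ (1+f/\bar\omega)^{-2}\le4\sum_{i\ge0}4^{-i}\one_{\{f<\sigma_i\}}. \]
Summing \eqref{eq:green} over $\sigma=\sigma_i$ with weights $4^{-i}\sigma_i$, we obtain
\[ \sum_{j=2}^lr_j^{2-n}\int_{B_{r_j}\setminus S}\frac{|\nabla u|^2}{(1+f/\bar\omega)^2}\,dx\le C\bar\omega\Theta. \]
By \eqref{eq:JN} and the Cauchy--Schwarz inequality,
\[ \sum_{j=2}^l\Big(r_j^{1-n}\int_{B_{r_j}\setminus S}|\nabla u|\,dx\Big)^2\le C\bar\omega\Theta. \]
By \eqref{eq:S}, the same sum with $S$ as the domain of integration is at most $C_l\ve_0^2\bar\omega^2$. This proves \eqref{eq:sq}.

\smallskip\noindent\emph{Step 2: Decay.}
Let $N\ge1$, let $\ve_0$ be small depending on $n$ and $N$, and let $B(x,Lr)\subset B$. By \eqref{eq:sq} with $l=N+1$, there is $k\in\{2,\dots,N+1\}$ such that
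\[ A(x,2^{-k}r)\le C\bar\omega/\sqrt N. \]
Applying \eqref{eq:sq} again, at the radius $2^{-k}r$ and with $l=N+3-k$, we find
\[ A(x,2^{-N-3}r)^2\le C\bar\omega^2\big(N^{-1/2}+C_{N+1}\ve_0\big). \]
We fix first $N$ and then $\ve_0$, depending only on $n$, so that the right-hand side is at most $\bar\omega^2/4$.

Put $\vartheta:=2^{-N-3}/L$. If $B=B(x_0,R)$ and $B(x,\varrho)\subset B(x_0,\vartheta R)$, then $B(x,\varrho/\vartheta)\subset B$, and hence $A(x,\varrho)\le\bar\omega/2$. Therefore
\[ \omega\big(B(x_0,\vartheta R)\big)\le\frac12\omega\big(B(x_0,R)\big)+C\ve\sqrt R. \]
Iteration gives $A(x_0,r)\le C\ve r^\alpha$ for $x_0\in B_{3/4}$ and $r\le1/4$, with some $\alpha=\alpha(n)>0$. By Morrey's lemma (\cite[Theorem~7.19]{GT}), the functions $d(u,q)$ are $\alpha$-H\"older on $B_{1/2}$ with constant $C\ve$. Letting $q$ run through a countable dense subset of the essential range of $u$ completes the proof.
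\end{proof}

\subsection{Local minimality}\label{ssc:min}

\begin{lemma}\label{lm:hardy}
Let $u$ have tension at most $h$, and suppose that $f=d(u,p)\le1/2$ on an open set $U$. Then every test function $\zeta$ supported in $U$ satisfies
\[ 2\int|\nabla u|^2\zeta^2\,d\mu\le\int|\nabla\zeta|^2\,d\mu+3\int h\zeta^2\,d\mu. \]
\end{lemma}

\begin{proof}
Put $y:=\cos f-1/2$. On $U$ we have $y\ge1/3$ and $\cos f\ge2y$. Apply \eqref{eq:comp} to $\eta:=\zeta^2/y$, and note that
\[ -\sin f\,\langle\nabla\eta,\nabla f\rangle=\langle\nabla\eta,\nabla y\rangle=|\nabla\zeta|^2-|\nabla\zeta-\zeta\nabla\log y|^2\le|\nabla\zeta|^2.\qedhere \]
\end{proof}

We shall use the following known result (\cite{Se}; see \cite{BF1}, \cite{ZZZ} for published proofs): \emph{an energy minimizing map from a Riemannian domain into a complete $\CAT(1)$-space, with image in a ball of radius less than $\pi/4$, is locally Lipschitz.}

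\begin{proposition}\label{pr:min}
If a weakly harmonic map $u$ is continuous near $x$, then it is energy minimizing and Lipschitz on a neighborhood of $x$.
\end{proposition}

\begin{proof}
Choose a neighborhood $U$ of $x$ on which $d(u,u(x))\le1/2$. Let $v\in W^{1,2}(M,X)$ agree with $u$ outside a compact subset of $U$. Lemma~\ref{lm:hardy} gives $\mathcal Q_u(\rho(u,v))\ge0$, and hence $0\le dE_u(\hat v)\le E(v)-E(u)$ by Lemma~\ref{lm:conv}. Since maps with the same trace can be glued (\cite[Theorem~1.12.3]{KS}), $u$ minimizes the energy for its boundary values on every small ball around $x$. The result quoted above now applies.
\end{proof}

\subsection{Regularity of critical points}

\begin{theorem}[Weakly harmonic maps from surfaces]\label{th:surf}
Let $\dim M=2$, and let $X$ be a complete $\CAT(1)$-space. Then every weakly harmonic map $u\in W^{1,2}(M,X)$ is locally Lipschitz and locally energy minimizing.
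\end{theorem}

\begin{proof}
Rescale a small ball in normal coordinates to $B_1$. The metric is then close to the Euclidean one, and the energy on $B_1$ is small. As $n=2$, the hypothesis of Theorem~\ref{th:eps} holds on all balls in $B_1$. So $u$ is continuous, and Proposition~\ref{pr:min} applies.
\end{proof}

\begin{theorem}[Stationary harmonic maps]\label{th:stat}
Let $\dim M=n\ge3$, let $X$ be a complete $\CAT(1)$-space, and let $u\in W^{1,2}(M,X)$ be stationary. Then
\[ \Sigma:=\Big\{x\in M\,\Big|\,\limsup_{r\downarrow0}r^{2-n}\int_{B(x,r)}|\nabla u|^2\,d\mu>0\Big\} \]
is closed and satisfies $\mathcal H^{n-2}(\Sigma)=0$. On $M\setminus\Sigma$, the map $u$ is locally Lipschitz and locally energy minimizing.
\end{theorem}

\begin{proof}
By (S1) we have $g_{u\circ\Phi_s}=\Phi_s^*g_u$. Hence stationarity means that
\[ \int\big\{2\langle g_u,\nabla Z\rangle-|\nabla u|^2\Div Z\big\}\,d\mu=0 \]
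for all compactly supported smooth vector fields $Z$. Take $Z=\zeta(\varrho)\varrho\nabla\varrho$, where $\varrho$ is the distance from a point $x$ and $\zeta$ is a non-increasing cut-off function. Since $g_u\ge0$, we obtain
\[ \int\big\{(2-n+K\varrho^2)\zeta(\varrho)-\varrho\zeta'(\varrho)\big\}|\nabla u|^2\,d\mu\ge0, \]
where $K$ is locally bounded in $x$. It follows in the usual way that $e^{Kr^2}r^{2-n}\int_{B(x,r)}|\nabla u|^2\,d\mu$ is non-decreasing for small $r$, locally uniformly in $x$.

Let $x\notin\Sigma$, and let $r$ be small. By this monotonicity, the scaled energy of every ball in $B(x,r/4)$ is bounded by a constant multiple of that of $B(x,r)$. So Theorem~\ref{th:eps} and Proposition~\ref{pr:min} show that $u$ is Lipschitz and minimizing near $x$. In particular, a neighborhood of $x$ is disjoint from $\Sigma$. Finally, $\mathcal H^{n-2}(\Sigma)=0$ because $|\nabla u|^2\in L^1$ (\cite[\S2.4.3]{EG}).
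\end{proof}

Stationarity cannot be omitted in Theorem~\ref{th:stat}: Rivi\`ere \cite{Ri} constructed weakly harmonic maps from the $3$-ball into $\Sph^2$ that are discontinuous everywhere.

\section{The gradient flow on surfaces}\label{sc:flow}

In this section $M$ is a closed surface. We show that Theorem~\ref{th:eps} can take the place of semi-convexity in the evolution variational inequality and the contraction property (compare \cite[Theorems~4.7, 4.8]{OP}). We do not address the existence of solutions.

\subsection{Setting and the main theorem}

\begin{definition}[Weak solutions]\label{df:flow}
A curve $(u_t)_{t\in[0,T]}$ in $W^{1,2}(M,X)$ with bounded energy is a \emph{weak solution of the harmonic map flow} if it satisfies the following two conditions.
\begin{enumerate}[(1)]
\item There is $0\le h\in L^2(M\times(0,T))$, called a \emph{speed}, such that $d(u_s,u_t)\le\int_s^th_r\,dr$ almost everywhere on $M$ whenever $s<t$.
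\item For almost every $t$ and all $v$ admissible for $u_t$,
\begin{equation}\label{eq:flow}
\limsup_{\delta\downarrow0}\int_M\frac{d^2(u_{t+\delta},v)-d^2(u_t,v)}{2\delta}\,d\mu\le dE_{u_t}(v).
\end{equation}
\end{enumerate}
\end{definition}

If $X$ is a closed Riemannian manifold and $v=\exp_{u_t}\xi$, then \eqref{eq:flow} reads $-\int\langle\partial_tu,\xi\rangle\,d\mu\le\int\langle\nabla u,\nabla\xi\rangle\,d\mu$. So we recover the usual weak solutions, among them those of Struwe \cite{St}. We measure the distance between maps by
\[ D(u,v):=\Big(\int_M\rho^2(u,v)\,d\mu\Big)^{1/2}. \]

\begin{theorem}[Contraction and uniqueness]\label{th:flow}
There are a universal constant $\ve_1>0$, and constants $R_0,C_M>0$ depending only on $M$, with the following properties. Let $u,u'$ be weak solutions into a complete $\CAT(1)$-space, with speeds $h,h'$.
\begin{enumerate}[{\rm(i)}]
\item Suppose that $R\le R_0$ and $\int_{B(x,R)}|\nabla u_t|^2\,d\mu\le\ve_1$ for all $x$ and $t$. Put $\lambda(t):=C_M(R^{-2}+\|h_t\|_{L^2}^2)$. Then, for all $v\in W^{1,2}(M,X)$ and almost all $t$,
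\begin{equation}\label{eq:EVI}
\frac12\frac d{dt}D^2(u_t,v)-\frac{\lambda(t)}2D^2(u_t,v)+E(u_t)\le E(v).
\end{equation}
If $u'$ satisfies the same hypothesis and $\lambda'$ is defined from $h'$, then
\begin{equation}\label{eq:contr}
D(u_t,u'_t)\le\exp\Big(\frac12\int_0^t(\lambda+\lambda')\,dr\Big)D(u_0,u'_0).
\end{equation}
\item Suppose that $u_0=u'_0$ and that
\begin{equation}\label{eq:jump}
\limsup_{t\downarrow s}E(u_t)\le E(u_s)+\frac{\ve_1}4\qquad\text{for all }s\in[0,T),
\end{equation}
and likewise for $u'$. Then $u=u'$. In particular, uniqueness holds among weak solutions with non-increasing energy.
\end{enumerate}
\end{theorem}

For smooth compact targets, (ii) is due to Freire \cite{Fr} and, with small upward jumps of the energy, to Rupflin \cite{Ru}. Without a condition on the energy, weak solutions of the flow can fail to be unique (\cite{To}).

\subsection{A preliminary estimate}

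\begin{lemma}\label{lm:form}
One can choose $\ve_1,R_0,C_M$ so that the following holds. Let $u\in W^{1,2}(M,X)$ have tension at most $h\in L^2(M)$, and suppose that $R\le R_0$ and $\int_{B(x,R)}|\nabla u|^2\,d\mu\le\ve_1$ for all $x$. Then, for every test function $\zeta$,
\[ \mathcal Q_u(\zeta)\ge-C_M\big(R^{-2}+\|h\|_{L^2}^2\big)\|\zeta\|_{L^2}^2. \]
\end{lemma}

\begin{proof}
Take $\ve\le\ve_0$ such that $C\ve\le1/2$ in Theorem~\ref{th:eps}, and put $\ve_1:=\ve^2/2$. Choose $R_0\le1$ so that $|g_{ij}-\delta_{ij}|\le\ve_0$ in normal coordinates on all balls of radius $R_0$. Put $r:=\min\{R,c/\|h\|_{L^2}\}$, where $c>0$ is a small universal constant.

The integral of $h$ over a ball of radius $\varrho\le r$ is at most $C\varrho\|h\|_{L^2}\le Cc\varrho/r$. Hence Theorem~\ref{th:eps} applies after rescaling $B(x,r)$ to $B_1$, and gives $d(u,u(x))\le1/2$ on $B(x,r/2)$ for every $x$.

Take finitely many Lipschitz functions $\chi_i\ge0$, each supported in a ball of radius $r/2$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C_Mr^{-2}$. Applying Lemma~\ref{lm:hardy} to $\chi_i\zeta$ and summing, we get
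\[ 2\int|\nabla u|^2\zeta^2\,d\mu\le\|\nabla\zeta\|_{L^2}^2+C_Mr^{-2}\|\zeta\|_{L^2}^2+3\|h\|_{L^2}\|\zeta\|_{L^4}^2. \]
By Ladyzhenskaya's inequality $\|\zeta\|_{L^4}^2\le C_M\|\zeta\|_{L^2}\|\zeta\|_{W^{1,2}}$, the last term is at most $\|\nabla\zeta\|_{L^2}^2+C_M(1+\|h\|_{L^2}^2)\|\zeta\|_{L^2}^2$. The claim follows after enlarging $C_M$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:flow}}

(i) Let $t$ be a Lebesgue point of $t\mapsto h_t\in L^2(M)$ at which \eqref{eq:flow} holds. Since
\[ d^2(u_{t+\delta},v)-d^2(u_t,v)\ge-2d(u_t,v)\int_t^{t+\delta}h_r\,dr, \]
the map $u_t$ has tension at most $h_t$. So Lemma~\ref{lm:form} applies to it.

Given $v\in W^{1,2}(M,X)$, let $\hat v$ be as in Lemma~\ref{lm:conv} with $u=u_t$. We claim that
\begin{equation}\label{eq:hat}
\rho^2(u_{t+\delta},v)-\rho^2(u_t,v)\le d^2(u_{t+\delta},\hat v)-d^2(u_t,\hat v)
\end{equation}
pointwise. Where $d(u_t,v)\ge\pi$, the left-hand side is non-positive and $\hat v=u_t$, so the claim is clear. Elsewhere $\hat v$ lies on the geodesic from $u_t$ to $v$, and hence
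\[ d(u_{t+\delta},v)\le d(u_t,v)+b,\qquad b:=d(u_{t+\delta},\hat v)-d(u_t,\hat v). \]
We have $\rho^2=\Psi(d)$, where $\Psi(a):=2-2\cos\min\{a,\pi\}$ is non-decreasing and $C^{1,1}$ with $\Psi''\le2$. Moreover, $\Psi'(d(u_t,v))=2d(u_t,\hat v)$. Thus the left-hand side of \eqref{eq:hat} is at most $2d(u_t,\hat v)b+b^2$, which equals the right-hand side.

Combining \eqref{eq:hat}, \eqref{eq:flow} and Lemmas~\ref{lm:conv}, \ref{lm:form}, we obtain
\begin{align*}
\limsup_{\delta\downarrow0}\frac{D^2(u_{t+\delta},v)-D^2(u_t,v)}{2\delta}
&\le E(v)-E(u_t)-\frac12\mathcal Q_{u_t}\big(\rho(u_t,v)\big)\\
&\le E(v)-E(u_t)+\frac{\lambda(t)}2D^2(u_t,v).
\end{align*}
As $t\mapsto D^2(u_t,v)$ is absolutely continuous, this is \eqref{eq:EVI}.

Now let $t$ be a Lebesgue point of both $\lambda$ and $\lambda'$, which belong to $L^1(0,T)$. Integrate \eqref{eq:EVI} for $u$ over $[t-\delta,t]$ with $v=u'_t$, and for $u'$ over $[t,t+\delta]$ with $v=u_t$. Divide by $\delta$ and let $\delta\downarrow0$, using the lower semi-continuity of $E$. The energy terms cancel when the two inequalities are added. By \cite[Lemma~4.3.4]{AGS}, the derivative of $D^2(u_t,u'_t)$ is bounded almost everywhere by the sum of the two upper Dini derivatives just estimated. Therefore
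\[ \frac d{dt}D^2(u_t,u'_t)\le\big(\lambda(t)+\lambda'(t)\big)D^2(u_t,u'_t) \]
for almost all $t$, and Gronwall's lemma gives \eqref{eq:contr}.

(ii) Let $s$ be the largest time such that $u=u'$ on $[0,s]$, and suppose that $s<T$. Choose $R\le R_0$ with $\int_{B(x,3R)}|\nabla u_s|^2\,d\mu\le\ve_1/4$ for all $x$. We claim that $u$ satisfies the hypothesis of (i) on $[s,s+\delta]$ for some $\delta>0$.

Otherwise there are $t_j\downarrow s$ and $x_j\to x$ with $\int_{B(x_j,R)}|\nabla u_{t_j}|^2\,d\mu>\ve_1$. The lower semi-continuity of the energy on $M\setminus\overline{B(x,2R)}$ then gives
\[ \liminf_{j\to\infty}2E(u_{t_j})\ge\ve_1+2E(u_s)-\frac{\ve_1}4, \]
which contradicts \eqref{eq:jump}. The same argument applies to $u'$. Hence \eqref{eq:contr} shows that $u=u'$ on $[s,s+\delta]$ for some $\delta>0$, contrary to the choice of $s$. \qed

\end{document}
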